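\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\gk}{\widehat{\mathfrak{g}}_k}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
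\newcommand{\sT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Sing}{\on{Sing}}
\newcommand{\pind}{\on{pind}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Fl}{\on{Fl}}
\newcommand{\Whit}{\mathsf{Whit}}
\newcommand{\vac}{\lvert 0\rangle}
\newcommand{\half}{\tfrac12}
\renewcommand{\mod}{\text{\textendash}\mathsf{mod}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{pro}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{re}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Localization for affine $\sW$-algebras of arbitrary nilpotent type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a localization theorem for the affine $\sW$-algebra attached to any nilpotent element of a simple Lie algebra. It holds at every noncritical level and for every affine Weyl group orbit of weights, regular or not. At negative level it identifies each linkage class of Category $\OO$ with an abelian category of Whittaker $D$-modules. This extends the theorem of Dhillon--Raskin, which concerns principal nilpotents and regular weights.

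The main step is an affine Skryabin equivalence for all nilpotent elements and all levels. From it we also deduce the Kac--Wakimoto conjecture that the Drinfeld--Sokolov reduction of a simple affine vertex algebra is simple or zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Localization}
The theorem of Beilinson and Bernstein \cite{BB} turns modules over a semisimple Lie algebra into $D$-modules on its flag variety. Kashiwara and Tanisaki \cite{KT} carried it over to affine Lie algebras. Dhillon and Raskin \cite{DR} then treated the principal affine $\sW$-algebra: at noncritical level, Whittaker $D$-modules on the enhanced affine flag variety with regular monodromy embed fully faithfully in its representations.

In this paper we remove two hypotheses from their theorem. The nilpotent element need not be principal, and the weight need not be regular.

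\subsection{$\sW$-algebras}

\subsubsection{}
To a simple Lie algebra $\fg$, a nilpotent element $f$ and a level $k\in\C$, Kac, Roan and Wakimoto \cite{KRW} attach a vertex algebra $\sW=\sW^k(\fg,f)$. It is the image of the affine vertex algebra $V^k$ under Drinfeld--Sokolov reduction $H^0_f$.

\subsubsection{}
For finite $\sW$-algebras, localization passes through Skryabin's equivalence \cite{Skr} with Whittaker modules for $\fg$. The argument of \cite{DR} likewise rests on Raskin's affine Skryabin theorem \cite{Ras}, which is proved for principal $f$. Our main task is to establish such a theorem for every $f$.

\subsection{Statement of the main results}

\subsubsection{}
Let $G$ be the simply connected group of $\fg$, $G_F$ its loop group, and $\gk$ the affine algebra. Fix a good grading $\fg=\bigoplus_{j\in\frac12\bZ}\fg_j$ for $f$, and give $\fg_jt^n$ the degree $n+j$. The elements of nonnegative degree define a parahoric subgroup $P$, with prounipotent radical $P^+$ and Levi factor $L$. Put
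\[
\fm=\bigoplus_{j\in\bZ^{>0}}\fg_jt^{-j},\qquad J_0=P^+\cdot\exp(\fm),\qquad \chi(at^n)=\delta_{n,-1}(f,a).
\]
Then $\chi$ is an additive character of $J_0$. Fix an Iwahori subgroup $I\subset P$, and let $W$ be the affine Weyl group.

\subsubsection{}
Suppose $k$ is noncritical. Call a weight $\lambda$ \emph{good} if it is regular, or if its stabilizer in $W$ is generated by simple reflections and it is antidominant (for $k$ negative) or dominant (for $k$ positive). Every dot orbit of $W$ contains a good weight, by Lemma \ref{l:good}.

The stabilizer of a good weight $\lambda$ defines a parahoric $Q\supset I$, with radical $Q^+$ and Levi factor $R$. Let $D_{k,\lambda}(\Fl_Q)$ be the DG category of twisted, weakly $R$-equivariant $D$-modules on $G_F/Q^+$ with the generalized central character of $\lambda$; see \eqref{e:geom}. For regular $\lambda$ these are the $\lambda$-monodromic $D$-modules on the enhanced affine flag variety. The geometric side of our theorem is
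\[
\Whit^f_{k,\lambda}(\Fl_Q):=D_{k,\lambda}(\Fl_Q)^{J_0,\chi}.
\]

\subsubsection{}
The algebraic side is the DG category $\sW\mod$ of Section \ref{sss:wmod}. Morphisms between its compact objects are computed in the derived category of all $\sW$-modules. Each central character $\theta$ of the Lie algebra $\fl$ of $L$ gives a Verma module $M_\theta$, induced from the corresponding central quotient of the finite $\sW$-algebra of $(\fl,f)$. Write $\pi$ for the Harish-Chandra map from weights to central characters of $\fl$.

\begin{theo}\label{t1}
Let $f$ be any nilpotent element, $k$ noncritical and $\lambda$ good. Global sections followed by Drinfeld--Sokolov reduction is a fully faithful functor
\[
\Whit^f_{k,\lambda}(\Fl_Q)\to\sW\mod.
\]
Its essential image is compactly generated by the $M_\theta$ with $\theta\in\pi(W\cdot\lambda)$.
\end{theo}

Let $\OO_\lambda$ be the smallest class of $\sW$-modules that contains these $M_\theta$ and is closed under quotients, extensions and direct sums. We show that it is also closed under submodules. Moreover the sum $\OO^{loc}$ of the $\OO_\lambda$ over all orbits is direct, and contains every positive energy module with finite-dimensional generalized energy eigenspaces.

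\begin{theo}\label{t2}
If moreover $k$ is negative and $\lambda$ is antidominant, the functor is $t$-exact and induces an equivalence
\[
\Whit^f_{k,\lambda}(\Fl_Q)^\heartsuit\simeq\OO_\lambda .
\]
In particular it preserves simple objects. At negative level every $\OO_\lambda$ arises in this way.
\end{theo}

For principal $f$, the group $J_0$ is the radical of an Iwahori subgroup, and by \cite[\S3]{DR} its Whittaker sheaves on the enhanced flag variety are the usual ones. So for principal $f$ and regular $\lambda$ we recover the embedding and the abelian equivalence of \cite[\S1.3]{DR}.

\subsubsection{}
The group $J_0$ is the first of a family of Moy--Prasad subgroups $J_r$, indexed by the rational numbers $r>0$ outside a discrete set. The algebra $\sW$ has strong generators $X(z)=\sum X_dz^{-d-\Delta}$ of conformal weights $\Delta\geqslant1$. Let $\sA_r$ be the category of $\sW$-modules on which the modes $X_d$ with $d>r(\Delta-\half)$ act locally nilpotently. Every $\sW$-module is the union of its submodules lying in the various $\sA_r$.

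\begin{theo}[Affine Skryabin equivalence]\label{t3}
Let $f$ and $k$ be arbitrary, the critical level included. On smooth $(J_r,\chi)$-equivariant $\gk$-modules, Drinfeld--Sokolov reduction is concentrated in one degree and gives an equivalence with $\sA_r$. The functor from $D^+(\sA_r)$ to the derived category of all $\sW$-modules is fully faithful.
\end{theo}

As an application we settle a conjecture of Kac--Roan--Wakimoto \cite{KRW} and Kac--Wakimoto \cite{KW2} on the simple quotient $L_k$ of $V^k$.

\begin{theo}\label{t4}
For every $k\in\C$ and every nilpotent $f$, with its Dynkin grading, $H^0_f(L_k)$ is either zero or the simple quotient of $\sW^k(\fg,f)$.
\end{theo}

\subsection{Relation to other work}

\subsubsection{}
For principal $f$, Theorem \ref{t3} is in substance due to Raskin \cite{Ras}, combined with the description of his filtration by local nilpotence in \cite[\S4]{DR}. The generalized vacuum modules and the rational slopes used below are modelled on those papers. For general $f$, Arakawa \cite{A11} studied the reduction of highest weight modules in the Ramond sector. Localization for finite $\sW$-algebras of general nilpotent type is developed in \cite{Gin,DF}.

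\subsubsection{}
Our category of sheaves for singular $\lambda$ is the affine form of that of Backelin--Kremnizer \cite{BK}. Campbell and Dhillon \cite{CD} proved singular localization for $\gk$ at integral levels and weights. Proposition \ref{p:km} follows their method, without the integrality hypothesis.

\subsubsection{}
Theorem \ref{t4} was known in many cases, including minimal and principal $f$ \cite{A05,A07,A11,AvE}. It is still stated as a conjecture in \cite{SYZ}.

\subsubsection{}
Theorems \ref{t1} and \ref{t2} exclude the critical level, for which we offer only Remark \ref{r:crit}. All our $\sW$-modules are untwisted. For non-principal $f$ we work with $(J_0,\chi)$-equivariance, and do not compare it with equivariance for the loop group of $\exp(\fg_{>0})$.

\subsection{Outline of the arguments}

\subsubsection{}
We give $at^n-\chi(at^n)$, for $a\in\fg_j$, the weight $r(\half-j)-(n+j)$. This degenerates $U(\gk)$ to a Weyl algebra with centre $\Sym\fg^f[t^{\pm1}]$, and degenerates the modes of $\sW$ to that centre. Every $(J_r,\chi)$-equivariant module has a canonical compatible filtration which is \emph{bounded below}, so the resulting spectral sequences converge. The finite-dimensional models for this are \cite{Skr,GG,Los}.

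\subsubsection{}
For Theorem \ref{t4}, it suffices to show that the reduction of the dual of $V^k$ has at most one line of singular vectors. Theorem \ref{t3} expresses these vectors as Lie algebra cohomology. A theorem of Kostant and Lynch lets us dualize, and the dual problem is a Koszul computation.

\subsection{Organization of the paper}
Section \ref{s2} fixes notation and states the results we quote. Section \ref{s3} introduces the filtrations, and Section \ref{s4} proves Theorem \ref{t3}. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s5}. Theorem \ref{t4} is proved in Section \ref{s6}, which does not depend on Section \ref{s5}.

\section{Preliminary material}\label{s2}

\subsection{Lie theoretic notation}

\subsubsection{}
Let $(\,,)$ be the normalized invariant form, and let the grading be given by an element $x$ of a Cartan subalgebra $\ft$. Goodness means that $f\in\fg_{-1}$, and that $\on{ad}f:\fg_j\to\fg_{j-1}$ is injective for $j\geqslant\half$ and surjective for $j\leqslant\half$. Thus $\fg^f\subset\fg_{\leqslant0}$. Put $\fu=\fg_{>0}$ and $\fc=\fg^f[t^{\pm1}]$. All $\gk$-modules are smooth, and the central element acts by $1$.

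Choose a graded complement $\fg'$ to $\fg^f$, and a homogeneous basis of $\fg$ adapted to $\fg=\fg^f\oplus\fg'$. A \emph{letter} is an element $y=at^n$ with $a$ in this basis. If $a\in\fg_j$, put
\[
\eta(y)=\half-j,\qquad d(y)=n+j,\qquad \nu_r(y)=r\,\eta(y)-d(y)\quad(r\in\bQ^{>0}).
\]
We call $\nu_r$ the \emph{weight}, and call $y$ \emph{$r$-negative} or \emph{$r$-positive} according to its sign. A \emph{word} is a finite, possibly empty, product of letters. We extend $\eta$, $d$ and $\nu_r$ additively to words.

\subsubsection{}
Put $\bar y=y-\chi(y)$ and $\omega(y,y')=\chi([y,y'])$. The form $\omega$ has radical $\fc$. For $j\geqslant\half$ it pairs $\fg_jt^n$ perfectly with $\fg'_{1-j}t^{-1-n}$. In $U(\gk)$ we have
\begin{equation}\label{e:comm}
[\bar y,\bar y']=\omega(y,y')+\overline{[y,y']}+k\,n\,\delta_{n+n',0}(a,a').
\end{equation}
Each nonzero term on the right has $d=d(y)+d(y')$. The three terms have $\eta$ equal to $\eta(y)+\eta(y')$ minus $0$, $\half$ and $1$ respectively.

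\subsubsection{}
Call $r$ a \emph{wall} if some letter has weight $0$, and \emph{generic} otherwise. A letter with $\eta=0$ has $d\neq0$. So the walls are discrete, unbounded, and bounded away from $0$.

For generic $r$, let $\fj_r$ be the closed span of the $r$-negative letters, namely those with $n+(1+r)j>r/2$. It is the Lie algebra of a prounipotent Moy--Prasad subgroup $J_r$. By \eqref{e:comm} it is a subalgebra of $\gk$, and $\chi$ is a character of it. For a $\gk$-module $N$, write $N_\chi$ for $N$ with $y\in\fj_r$ acting by $\bar y$. Lie algebra cohomology is always continuous.

The subscript $0$ stands for any $r$ below the first wall. Let $\fp^+$ be the closed span of the letters with $d>0$, and let $\fl$ and $\fp^-$ be the spans of those with $d=0$ and $d<0$. Then $\fj_0=\fp^+\oplus\fm$. The reductive algebra $\fl\simeq\bigoplus_{j\in\bZ}\fg_j$ has an even good grading for $f$, with positive part $\fm$.

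\subsection{The $\sW$-algebra}

\subsubsection{}
Let $\sF$ be the Fock module for operators $\Phi_y$, $y\in\fg_{1/2}[t^{\pm1}]$, with $[\Phi_y,\Phi_{y'}]=-\omega(y,y')$. Its vacuum $\vac$ is killed by $\Phi_y$ for $y\in\fg_{1/2}[t]$. We let $y\in\fu(\!(t)\!)$ act on $\sF$ by $\Phi_y$ if $j=\half$, and by $-\chi(y)$ if $j\geqslant1$.

Let $\Lambda$ be the Fock module for the Clifford generators $\varphi_y,\varphi_y^*$, of degrees $-1$ and $1$, indexed by the letters in $\fu[t^{\pm1}]$. Its vacuum is killed by $\varphi_y$ for $y\in\fu[t]$, and by $\varphi^*_y$ for the other $y$. The BRST complex of a $\gk$-module $N$ is
\[
C(N)=N\otimes\sF\otimes\Lambda,\qquad
\partial=\sum_yD_y\varphi_y^*-\half\sum_{y,y'}\varphi^*_y\varphi^*_{y'}\varphi_{[y,y']},
\]
where $D_y$ is the action of $y$ on $N\otimes\sF$. Write $H^i_f(N)$ for its cohomology. This is the complex of \cite{KRW}, with $f$ replaced by its conjugate $-f$. It is a DG module over the DG vertex superalgebra $C(V^k)$, and $\sW=H^0_f(V^k)$.

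For $a\in\fg_j$, the fields $a,\Phi_a,\varphi_a$ have conformal weight $1-j$, and $\varphi^*_a$ has conformal weight $j$. We quote the following from \cite[Theorem 4.1]{KW1}.

\begin{theo}\label{t:kw}
For each basis vector $a\in\fg^f_j$ there is a cocycle $X^a\in C(V^k)$ of conformal weight $1-j$ with the following property. The difference $X^a-a$ is a linear combination of normally ordered products of currents in $\fg_{\leqslant0}$, the fields $\Phi,\varphi,\varphi^*$, and their derivatives, and each product has at least two factors or at least one derivative. The classes of the $X^a$ strongly generate $\sW$.
\end{theo}

\subsubsection{}
For a letter $y=at^n\in\fc$, put $X_y=X^a_{(n)}$. Give $X_y,\Phi_y,\varphi_y$ the same $(\eta,d)$ as $y$, and give $\varphi_y^*$ the opposite. Then every mode of a generating field of conformal weight $\Delta$ has $\eta=\Delta-\half$ and lowers conformal weight by $d$.

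Consider a normally ordered product of conformal weight $\Delta$, with $\ell$ factors and $m$ derivatives. Each of its modes acts on a given vector as a finite combination of words with $\eta=\Delta-m-\ell/2$. This has two consequences.
\begin{enumerate}
\item[(W1)] On each vector of $C(N)$, the operator $X_y-y$ is a finite combination of words with $d=d(y)$ and $\eta\leqslant\eta(y)-\half$.
\item[(W2)] On each vector of a $\sW$-module, $[X_y,X_{y'}]$ is a finite combination of words in the $X$'s with $d=d(y)+d(y')$ and $\eta\leqslant\eta(y)+\eta(y')-\half$.
\end{enumerate}
For (W2), use the commutator formula and note that $X^a_{(i)}X^{a'}$ has conformal weight at most $\eta(y)+\eta(y')$ for $i\geqslant0$. The empty word is no exception, since $\eta\geqslant\half$ on $\fc$.

\subsection{Categories and group actions}

\subsubsection{}
We use the formalism of categorical loop group actions as set out in \cite[\S2]{DR}. Thus $D_k(G_F)$ acts on the renormalized DG category $\gk\mod$. Invariants for $(J_r,\chi)$ form a full subcategory of any $D_k(G_F)$-module. The category $\gk\mod^{J_r,\chi}$ is compactly generated by
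\[
\bV_r=\on{ind}_{\fj_r}^{\gk}\C_\chi,
\]
and $\RHom(\bV_r,N)=C^*(\fj_r,N_\chi)$. Its bounded below part is the bounded below derived category of its heart \cite{FG2,Ras}.

\subsubsection{}
For a parahoric $Q\supset I$ with Levi factor $R$, write $\fr\mod$ for the DG category of modules over the centrally extended Lie algebra of $R$. Write $\fr\mod_\theta$ for the complexes whose cohomology has generalized central character $\theta$. Parabolic induction $\pind_Q:\fr\mod\to\gk\mod$ is $Q$-equivariant. It sends the Verma module $\bM^R_\mu$ to the Verma module $\bM_\mu$.

\subsection{Weights}
In this subsection $k\neq-h^\vee$. We call $k$ \emph{positive} if $k+h^\vee\in\bQ^{>0}$, and \emph{negative} otherwise. We take $\ft\subset\on{Lie}I$, and let $W$ act on $\ft^*$ by the level $k$ dot action determined by $I$. A weight $\lambda$ is \emph{antidominant} if $\langle\lambda+\rho,\check\alpha\rangle\notin\bZ^{>0}$ for all positive real coroots $\check\alpha$, where $\rho$ is the affine Weyl vector. It is \emph{dominant} if these numbers avoid $\bZ^{<0}$.

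\begin{lem}\label{l:good}
Every orbit contains a weight whose stabilizer is generated by simple reflections, and which is antidominant if $k$ is negative and dominant if $k$ is positive.
\end{lem}

\begin{proof}
Choose a $\bQ$-linear map $\phi:\C\to\mathbb R$ with $\phi(1)=1$ that is injective on the $\bQ$-span of $1$, $k$ and the coordinates of $\lambda$. For negative $k$ we can also arrange that $\phi(k+h^\vee)<0$. Then $\phi(\lambda+\rho)$ is a real weight of nonzero level with the same stabilizer as $\lambda+\rho$. Move it into the closed antidominant or dominant chamber, according to the sign of its level.
\end{proof}

\subsubsection{}
We use four standard facts. Write $\mathring I$ for the radical of $I$.
\begin{enumerate}
\item[(F1)] The category $\fr\mod_\theta$ is generated, under colimits and the action of $R$, by any one Verma module with central character $\theta$. Its $\mathring I$-invariants are generated by these Verma modules. This follows from the computation of global twisted differential operators in \cite{BB}; cf.\ \cite{CD}.

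\item[(F2)] For a $D_k(G_F)$-module $\sD$, the convolutions $j_{w,!},j_{w,*}:\sD^{I,\mu}\to\sD^{I,w\cdot\mu}$ are multiplicative along reduced words, and $j_{w,!}$ is inverse to $j_{w^{-1},*}$. Let $s$ be a simple reflection with coroot $\check\alpha$. Then $j_{s,!}\star\bM_\mu\simeq\bM_{s\cdot\mu}$ if $\langle\mu+\rho,\check\alpha\rangle\notin\bZ^{>0}$, and $j_{s,*}\star\bM_\mu\simeq\bM_{s\cdot\mu}$ if $\langle\mu+\rho,\check\alpha\rangle\notin\bZ^{<0}$. This is a calculation for $\mathfrak{sl}_2$, and holds also for $\bM_\mu^R$ when $s$ lies in the Weyl group of $R$.

\item[(F3)] The weight space $H^*(\on{Lie}\mathring I,\bM_\mu)_{\mu'}$, which computes $(I,\mu')$-equivariant maps $\bM_{\mu'}\to\bM_\mu$, is $\C$ for $\mu'=\mu$. If it is nonzero and $\mu'\neq\mu$, then $\mu'\in W\cdot\mu$, $\mu$ is not antidominant, and $\mu'$ is not dominant. This is the linkage principle \cite{KK,DGK}.

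\item[(F4)] If $Y\in\sD^{I,\mu}$ is compact, then $-\star Y:D_k(G_F/I,\mu)\to\sD$ has a continuous $G_F$-equivariant right adjoint. This comes from the ind-properness of $G_F/I$; cf.\ \cite[\S3]{CD}.
\end{enumerate}

\section{Filtrations and Drinfeld--Sokolov reduction}\label{s3}

In this section we compute the reduction of a $(J_r,\chi)$-equivariant module by passing to an associated graded. The level is arbitrary.

\subsection{Admissible filtrations}
We treat two cases together. A \emph{module} is either a $\gk$-module, on which a letter $y$ acts by $\bar y$, or a $\sW$-module, on which the letters $y\in\fc$ act by $X_y$.

\begin{lem}\label{l:straight}
Fix a total order on the letters. For any word $\by$ and vector $v$, the vector $\by v$ is a finite combination of vectors $\by'v$ with $\by'$ ordered, $d(\by')=d(\by)$ and $\eta(\by')\leqslant\eta(\by)$. In particular $\nu_r(\by')\leqslant\nu_r(\by)$ for all $r$.
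\end{lem}

\begin{proof}
Exchange adjacent letters using \eqref{e:comm} or (W2). In the first case the correction terms are shorter. In the second they have smaller $\eta\in\half\bZ^{\geqslant0}$. Induct on the length, respectively on $\eta$, and then on the number of inversions.
\end{proof}

\subsubsection{}
Fix $r$. Let $\Sing_rM$ be the space of \emph{singular} vectors, those killed by all negative letters. Let $\sC_r$, respectively $\sA_r$, be the category of $\gk$-modules, respectively $\sW$-modules, in which each vector is killed by all sufficiently long words in negative letters. For generic $r$, $\sC_r$ is the heart of $\gk\mod^{J_r,\chi}$.

By smoothness, only finitely many negative words of a given length act nontrivially on a given vector. It follows that $\sC_r$ and $\sA_r$ are closed under extensions. They are clearly closed under subquotients and direct sums, and each nonzero object has a nonzero singular vector.

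Filtrations will be indexed by a discrete subgroup of $\bQ$ containing $r/2$ and all weights. An increasing filtration $F_pM$ is \emph{admissible} if it is exhaustive, $F_pM=0$ for $p<0$, and $yF_pM\subset F_{p+\nu_r(y)}M$ for all letters $y$. By \eqref{e:comm}, the letters then satisfy $[y,y']=\omega(y,y')$ on $\gr M$ in the first case. By (W2), $\gr M$ is a $\Sym\fc$-module in the second. The \emph{canonical} filtration is
\[
F^{can}_pM=\{v:\by v=0\text{ for all words $\by$ with }\nu_r(\by)<-p\}.
\]

\begin{lem}\label{l:can}
\begin{enumerate}
\item A module lies in $\sC_r$, respectively $\sA_r$, if and only if it has an admissible filtration. In that case $F^{can}$ is admissible.
\item We have $F_0^{can}M=\Sing_rM$, and the singular vectors of $\gr^{can}M$ lie in degree $0$.
\item If $F$ is admissible and the singular vectors of $\gr M$ lie in degree $0$, then $\Sing_rM=F_0M$.
\end{enumerate}
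\end{lem}

\begin{proof}
Apply Lemma \ref{l:straight} with the negative letters on the right. It shows that, for $p\geqslant0$, membership in $F_p^{can}$ can be tested on words in negative letters. This gives $F_0^{can}=\Sing_r$. It also shows that $F^{can}$ is exhaustive on objects of $\sC_r$ and $\sA_r$, since only finitely many negative words act nontrivially on a given vector. The rest of (1) is immediate.

Let $p>0$, and suppose $v\in F_p^{can}$ satisfies $yv\in F^{can}_{<p+\nu_r(y)}$ for all negative $y$. Then $v$ is killed by every negative word $\by'y$ of weight at most $-p$, so $v\in F^{can}_{<p}$. This proves (2). For (3), $F_0M$ is singular, and the symbol of a singular vector is singular.
\end{proof}

\subsection{Exactness}
Let $r$ be generic. Let $\delta_r$ be the number of negative letters in $t^{-1}\fu[t^{-1}]$. Let $\Omega\in\Lambda$ be obtained from the vacuum by applying the corresponding $\varphi_y$; it has degree $-\delta_r$. All letters in $\fu[t]$ are negative. Hence $\Omega$ is killed by $\varphi_y$ for $y$ negative, and by $\varphi_y^*$ for $y$ positive. Put
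\[
\Psi_r(N)=H_f^{-\delta_r}(N).
\]

\begin{pro}\label{p:gr}
Let $N$ be a $\gk$-module with an admissible filtration. Let $N'\subset\gr N$ be the subspace killed by the negative letters in $\fg'[t^{\pm1}]$. Then $H^i_f(N)=0$ for $i\neq-\delta_r$, and $\Psi_r(N)$ has an admissible filtration with $\gr\Psi_r(N)\simeq N'$ as graded $\Sym\fc$-modules.
\end{pro}

\begin{proof}
Grade $\sF$ and $\Lambda$ by weight, with $\vac$ and $\Omega$ in weight $0$. Both gradings are nonnegative, with one-dimensional weight zero part. The tensor product filtration on $C(N)$ is therefore exhaustive and vanishes in negative degrees. The first sum in $\partial$ preserves it, and the cubic term lowers it by $r/2$. So
\[
\gr C(N)=\gr N\otimes\sF\otimes\Lambda,\qquad \gr\partial=\sum_yD_y\varphi^*_y,
\]
where now $D_y=y+\Phi_y$ for $j=\half$, and $D_y=y$ for $j\geqslant1$. These operators commute.

We choose operators $B_y$ dual to the $D_y$. For $y\in\fg_jt^n$ with $j\geqslant1$, take $B_y\in\fg'_{1-j}t^{-1-n}$. For $j=\half$, take $B_y$ in the span of the $y'-\Phi_{y'}$ with $y'\in\fg_{1/2}t^{-1-n}$. Since $\omega$ is perfect on these spaces, we can arrange $[D_y,B_{y'}]=\delta_{y,y'}$. The $B_y$ commute, and $B_y$ has weight $-\nu_r(y)\neq0$. Together the $D_y$ and $B_y$ span the same space as $\fg'[t^{\pm1}]$ and the $\Phi_y$.

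A nonnegatively graded module over such a Heisenberg algebra is the tensor product of its vacuum space with the Fock module. Thus
\[
\gr N\otimes\sF=N'\otimes\C[D_y:y\text{ positive}]\otimes\C[B_y:y\text{ negative}].
\]
So $\gr C(N)$ is the tensor product of $N'$ with the two-term complexes
\[
\C[D_y]\varphi_y\xrightarrow{\ D_y\ }\C[D_y]\quad(y\text{ positive}),\qquad
\C[B_y]\xrightarrow{\ \partial/\partial B_y\ }\C[B_y]\varphi_y^*\quad(y\text{ negative}).
\]
Its cohomology is $N'\otimes\vac\otimes\Omega$, which lies in degree $-\delta_r$. The filtration is exhaustive and bounded below, so the spectral sequence converges, and it degenerates. Finally, by (W1), $X_y$ shifts the filtration by $\nu_r(y)$ and has symbol $y$.
\end{proof}

\begin{cor}\label{c:sing}
The functor $\Psi_r:\sC_r\to\sA_r$ is exact and commutes with direct sums. The map $v\mapsto[v\otimes\vac\otimes\Omega]$ is an isomorphism $\Sing_rN\simeq\Sing_r\Psi_r(N)$. In particular $\Psi_r$ is faithful.
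\end{cor}

\begin{proof}
Apply the proposition to the canonical filtration. A singular vector of $N'$ is singular in $\gr N$, so it has degree $0$. By Lemma \ref{l:can}, $\Sing_r\Psi_r(N)=N'_0=\Sing_rN$.
\end{proof}

\subsubsection{}
Define the \emph{generalized vacuum module} $\sW_r=\Psi_r(\bV_r)$. Let $1_r\in\sW_r$ be the singular vector corresponding to the generator of $\bV_r$.

\begin{cor}\label{c:vac}
For any order on the letters, the vectors $\by1_r$, with $\by$ an ordered word in the positive letters of $\fc$, form a basis of $\sW_r$. For every $\sW$-module $M$ we have $\Hom(\sW_r,M)=\Sing_rM$.
\end{cor}

\begin{proof}
Filter $\bV_r$ by the weight of the words applied to its generator. By the PBW theorem this filtration is admissible, and $\gr\bV_r$ is the symmetric algebra on the positive letters. So $\bV_r'$ is the symmetric algebra on the positive letters of $\fc$, and the first claim follows.

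Let $v\in\Sing_rM$. By Lemma \ref{l:straight}, the submodule of $\sW_r\oplus M$ generated by $(1_r,v)$ is spanned by ordered positive words applied to $(1_r,v)$. It therefore projects isomorphically onto $\sW_r$, and is the graph of the required map.
\end{proof}

\section{The affine Skryabin equivalence}\label{s4}

Here we prove Theorem \ref{t3}. Write $\sA$ for the abelian category of all $\sW$-modules; $\Ext$ is computed in $\sA$. The parameters $r,r',r''$ are generic.

Since $\eta\geqslant\half$ on $\fc$, an $r'$-negative letter of $\fc$ is $r$-negative whenever $r\leqslant r'$. Thus $\sA_r\subset\sA_{r'}$. By smoothness, any vector of any $\sW$-module lies in $\Sing_r$ for $r\gg0$. So the $\sW_r$ generate $\sA$, which is a Grothendieck category, and every module is the union of its submodules lying in the $\sA_r$.

\subsection{The abelian equivalence}

\begin{lem}\label{l:sub}
For $N\in\sC_r$, every submodule of $\Psi_r(N)$ is $\Psi_r(N_1)$ for some submodule $N_1\subset N$. The functor $\Psi_r$ is fully faithful.
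\end{lem}

\begin{proof}
Given $M\subset\Psi_r(N)$, let $N_1$ be the largest submodule with $\Psi_r(N_1)\subset M$. Suppose $M/\Psi_r(N_1)\subset\Psi_r(N/N_1)$ is nonzero. Then it contains a nonzero singular vector. By Corollary \ref{c:sing}, this vector is the image of $1_r$ under $\Psi_r(g)$ for some nonzero $g:\bV_r\to N/N_1$. As $1_r$ generates $\sW_r$, we get $\Psi_r(\on{im}g)\subset M/\Psi_r(N_1)$. This contradicts maximality.

The graph of a map $\Psi_r(N)\to\Psi_r(\widetilde N)$ is therefore $\Psi_r(N_1)$ for some $N_1\subset N\oplus\widetilde N$. The projection $N_1\to N$ is an isomorphism, because $\Psi_r$ is exact and faithful. So $N_1$ is the graph of a map, and $\Psi_r$ is full.
\end{proof}

\begin{lem}\label{l:ext1}
Let $K$ be injective in $\sC_r$, and put $M=\Psi_r(K)$. Then $\Ext^1(\sW_{r'},M)=0$ for all $r'\geqslant r$.
\end{lem}

\begin{proof}
We first compute $\gr M$ for the filtration induced by $F^{can}K$. Let $U$ be the subalgebra of $U(\gk)$ generated by the $\bar y$ with $y$ an $r$-negative letter. Let $U_{<-p}$ be the ideal spanned by the words of weight less than $-p$. Then $F^{can}_pK=\Hom_U(U/U_{<-p},K)$.

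The functor $\Hom_U(-,K)$ is exact on subquotients of $U/U_{<-p}$, since inducing them to $\gk$ is exact and gives objects of $\sC_r$. Hence $\gr_pK=\Hom(\gr_{-p}U,\Sing_rK)$. By the PBW theorem, $\gr K$ is the space of $\Sing_rK$-valued polynomials in variables dual to the negative letters, and these letters act by partial derivatives. By Proposition \ref{p:gr}, $\gr M$ has the same description with the negative letters of $\fc$.

Now take an extension of $\sW_{r'}$ by $M$, and a lift $v$ of $1_{r'}$. Let $S$ be the set of $r'$-negative letters of $\fc$. For $y\in S$ we have $yv\in M$, and almost all of these vectors vanish. If some does not, let $p>0$ be the least index such that
\[
yv\in F_{p+\nu_r(y)}M\qquad\text{for all }y\in S.
\]
Let $m_y\in\gr_{p+\nu_r(y)}M$ be the symbol of $yv$.

Let $y,y'\in S$, and order the letters so that those of $S$ come last. By (W2) and Lemma \ref{l:straight}, $(yy'-y'y)v$ is a combination of vectors $\by v$, with $\by$ ordered and
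\[
\nu_{r'}(\by)<0,\qquad \nu_r(\by)\leqslant\nu_r(y)+\nu_r(y')-r/2.
\]
The first inequality forces $\by$ to end in a letter of $S$. The second then gives $\by v\in F_{<p+\nu_r(y)+\nu_r(y')}M$. Thus $y\,m_{y'}=y'm_y$.

By the polynomial Poincar\'e lemma there is $m\in\gr_pM$ with $ym=m_y$ for all $y\in S$. Subtracting a lift of $m$ from $v$ lowers $p$. After finitely many steps $v$ is $r'$-singular, and the extension splits by Corollary \ref{c:vac}.
\end{proof}

\begin{pro}\label{p:abelian}
The functor $\Psi_r:\sC_r\to\sA_r$ is an equivalence.
\end{pro}

\begin{proof}
By Lemma \ref{l:sub}, $\Psi_r$ is fully faithful, and its essential image is closed under subquotients and direct sums. So any $M\in\sA_r$ has a largest submodule $M_1=\Psi_r(N)$ in the image.

Suppose $M_1\neq M$. Choose a nonzero map $\sW_r\to M/M_1$, and let $\widetilde M$ be the pulled back extension of $\sW_r$ by $M_1$. Embed $N$ in an injective $K\in\sC_r$. By Lemma \ref{l:ext1}, the inclusion $M_1\to\Psi_r(K)$ extends to $\widetilde M$. Hence $\widetilde M$ embeds in $\Psi_r(K\oplus\bV_r)$ and lies in the essential image. So does its image in $M$, which strictly contains $M_1$. This is a contradiction.
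\end{proof}

\subsection{Crossing a wall}\label{ss:wall}
Let $r'<r''$ be separated by exactly one wall $s$. Let $\fz$ be the finite-dimensional span of the letters of $\fc$ with $\nu_s=0$. Then $\Sing_{r''}M=\Sing_sM$ is the zeroth step of the canonical filtration for $s$. So $\fz$ preserves $\Sing_{r''}M$, and by (W2) it acts there by commuting operators. Its common kernel is $\Sing_{r'}M$.

It follows that $\Sym\fz$ acts on $\sW_{r''}$ by endomorphisms, with $\sW_{r''}/\fz=\sW_{r'}$. The action is free, by Corollary \ref{c:vac} with the letters of $\fz$ ordered last. The Koszul resolution of $\sW_{r'}$ then gives a spectral sequence
\begin{equation}\label{e:ss}
H^p\big(\fz,\Ext^q(\sW_{r''},M)\big)\Longrightarrow\Ext^{p+q}(\sW_{r'},M).
\end{equation}

\begin{pro}\label{p:acyclic}
If $M$ is injective in $\sA_r$, then $\Ext^q(\sW_{r'},M)=0$ for all $q>0$ and $r'\geqslant r$.
\end{pro}

\begin{proof}
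The case $q=1$ follows from Lemma \ref{l:ext1} and Proposition \ref{p:abelian}. Take $r\leqslant r'<r''$ as above. The letters of $\fz$ are $r$-negative, so they act locally nilpotently on $\Sing_{r''}M$. By \eqref{e:ss} and the case $q=1$, we have $H^1(\fz,\Sing_{r''}M)=0$. So $\Sing_{r''}M$ is injective among locally nilpotent $\Sym\fz$-modules, and $H^p(\fz,\Sing_{r''}M)=0$ for all $p>0$.

Now let $q>1$, and assume the claim in degrees $1,\dots,q-1$ for all $r'\geqslant r$. Then \eqref{e:ss} shows that
\[
\Ext^q(\sW_{r'},M)\to\Ext^q(\sW_{r''},M)
\]
is injective. On the other hand, let $M^\bullet$ be an injective resolution of $M$ in $\sA$. The colimit of these groups as $r'\to\infty$ is the $q$th cohomology of $\bigcup_{r'}\Sing_{r'}M^\bullet=M^\bullet$, which is zero. So they all vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Only the derived assertion remains. Let $\mathrm T:\sA\to\sA_r$ be the right adjoint to the inclusion. It suffices to show that $R^q\mathrm T(M)=0$ for $q>0$ and $M$ injective in $\sA_r$. Suppose $q>0$ is the least degree in which this fails. The Grothendieck spectral sequence gives
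\[
\Ext^q(\sW_r,M)=\Sing_rR^q\mathrm T(M)\neq0,
\]
contrary to Proposition \ref{p:acyclic}.
\end{proof}

\subsubsection{}\label{sss:wmod}
Following \cite{Ras}, define $\sW\mod$ as the ind-completion of the thick subcategory of $D^b(\sA)$ generated by the $\sW_r$. Let $\sW\mod^{\leqslant r}$ be the full subcategory generated by $\sW_r$. Give it the $t$-structure whose connective part is generated by $\sW_r$. By Theorem \ref{t3}, $\Psi_r$ identifies the thick subcategories generated by $\bV_r$ and $\sW_r$. We obtain a $t$-exact equivalence
\begin{equation}\label{e:dg}
\Psi_r:\gk\mod^{J_r,\chi}\simeq\sW\mod^{\leqslant r}\subset\sW\mod .
\end{equation}
In particular, the bounded below part of $\sW\mod^{\leqslant r}$ is $D^+(\sA_r)$. The $t$-exactness in Theorem \ref{t2} refers to this $t$-structure on $\sW\mod^{\leqslant0}$.

\section{The localization theorem}\label{s5}

Throughout this section, until Remark \ref{r:crit}, the level is noncritical. We localize $\gk$-modules, take $(J_0,\chi)$-invariants, and apply \eqref{e:dg}.

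\subsection{The fully faithful embedding}
Let $\lambda$ be good, with parahoric $Q$ and stabilizer $W_Q$. Let $\vartheta$ be the central character of $\bM^R_\lambda$. We define
\begin{equation}\label{e:geom}
\sD=D_{k,\lambda}(\Fl_Q):=D_k(G_F)\underset{D_k(Q)}\otimes\fr\mod_\vartheta .
\end{equation}
This is the category of sections of a bundle of categories on $\Fl_Q=G_F/Q$ with fibre $\fr\mod_\vartheta$. It has the corresponding $t$-structure, for which the insertion of the fibre at the base point is $t$-exact. The functor $\pind_Q$ induces the $G_F$-equivariant functor of global sections $\Gamma:\sD\to\gk\mod$.

\begin{pro}\label{p:km}
The functor $\Gamma$ is fully faithful. It is $t$-exact if $k$ is negative and $\lambda$ is antidominant.
\end{pro}

\begin{proof}
For regular $\lambda$, full faithfulness is Kashiwara--Tanisaki localization in the form stated in \cite[\S6.1]{DR}. So assume that $\lambda$ is as in Lemma \ref{l:good}.

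Let $Y\in\sD^{I,\lambda}$ be $\bM_\lambda^R$, inserted at the base point. It is compact, $\Gamma(Y)=\bM_\lambda$, and $Y$ generates $\sD$ under $G_F$ by (F1). Let $\mathrm R_Y$ and $\mathrm R_\bM$ be the right adjoints given by (F4). It suffices to show that $\mathrm R_Y\to\mathrm R_\bM\circ\Gamma$ is an isomorphism. Both functors are continuous and equivariant, so we may check this on $Y$.

We test the resulting map of $(I,\lambda)$-equivariant sheaves against the standard objects. We must then show that
\begin{equation}\label{e:test}
\RHom(j_{w,!}\star Y,Y)\to\RHom(j_{w,!}\star\bM_\lambda,\bM_\lambda)
\end{equation}
is an isomorphism whenever $w\cdot\lambda-\lambda$ is integral. Here maps are taken in the equivariant categories.

If $w\in W_Q$, then $j_{w,!}\star Y\simeq Y$ by (F2). Both sides of \eqref{e:test} are spanned by the identity, by (F3).

Suppose $w\notin W_Q$. The left side is $\RHom(Y,j_{w^{-1},*}\star Y)$. It vanishes, because the second argument is a $*$-pushforward from $Iw^{-1}Q/Q$, which misses the base point. For the right side, apply (F2) along a reduced word. At negative level we obtain $\RHom(\bM_{w\cdot\lambda},\bM_\lambda)$ with $\lambda$ antidominant. At positive level we obtain $\RHom(\bM_\lambda,\bM_{w^{-1}\cdot\lambda})$ with $\lambda$ dominant. Both vanish by (F3).

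Now let $k$ be negative and $\lambda$ antidominant. We use the theorem that $-\star\bM_\lambda:D_k(G_F/I,\lambda)\to\gk\mod$ is then $t$-exact, whether or not $\lambda$ is regular \cite[\S7.15]{BD}, \cite{FG1}. This functor is $\Gamma\circ p_*$, where $p_*$ takes sections along the fibres of $G_F/I\to G_F/Q$.

Let $X\in\sD^\heartsuit$ be killed by $\ker\vartheta$, and let $\widetilde X$ be its fibrewise underived localization. Since $\lambda$ is antidominant for $R$, \cite{BB} gives $p_*\widetilde X\simeq X$. So $\Gamma(X)$ lies in the heart. Every object of $\sD^\heartsuit$ is an increasing union of iterated extensions of such $X$. Therefore $\Gamma$ is $t$-exact.
\end{proof}

\subsection{Identification of compact generators}

\subsubsection{}
Let $Z$ be the centre of the enveloping algebra of $\fl\subset\gk$, and let $E=\on{ind}_\fm^\fl\C_\chi$. Then $\bV_0=\pind_PE$. The module $E$ is flat over the polynomial ring $Z$, because $\chi+\fm^\perp$ is transverse to the coadjoint orbits \cite{GG}. Put
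\[
E_\theta=E/(\ker\theta)E,\qquad\Delta_\theta=\pind_PE_\theta,\qquad M_\theta=\Psi_0(\Delta_\theta).
\]
By flatness, these have finite Koszul resolutions by copies of $E$, $\bV_0$ and $\sW_0$. In particular $E_\theta$ compactly generates the $(\fm,\chi)$-equivariant objects of $\fl\mod_\theta$.

Grade $\bV_0$ and $\sW_0$ by \emph{energy}, that is, by $-d$. Corollary \ref{c:sing} identifies the energy zero part of $\sW_0$ with $(E_\chi)^\fm$, the finite $\sW$-algebra of $(\fl,f)$. Thus $M_\theta=\sW_0/(\ker\theta)\sW_0$ is the module described in the introduction. For principal $f$ it is the Verma module of \cite{DR}.

\begin{pro}\label{p:image}
Let $\gk\mod_\lambda$ be the essential image of $\Gamma$. Its $(J_0,\chi)$-invariants are generated by the $\Delta_\theta$ with $\theta\in\pi(W\cdot\lambda)$.
\end{pro}

\begin{proof}
The category $\gk\mod_\lambda$ is generated under $G_F$ by $\bM_\lambda$. Let $\mathcal S$ be generated under colimits and shifts by the $\bM_\mu$ with $\mu\in W\cdot\lambda$. Apply (F1) to the minimal parahoric $Q_s$ of a simple reflection $s$. It shows that the $Q_s$-category generated by $\bM_\mu$ contains $\bM_{s\cdot\mu}$, and that its $\mathring I$-invariants are generated by these two modules. Hence $\mathcal S\subset\gk\mod_\lambda$, and $\mathcal S$ is stable under convolution with $D_k(\mathring I\backslash Q_s/\mathring I)$. These categories generate $D_k(\mathring I\backslash G_F/\mathring I)$ monoidally. So $\mathcal S$ is the category of $\mathring I$-invariants in $\gk\mod_\lambda$.

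The $P^+$-invariants of $\gk\mod_\lambda$ are generated by the objects $\mathcal G\star\bM_\lambda$, with $\mathcal G$ a $P^+$-equivariant sheaf on $G_F/I$. Modulo $P^+$, each $P$-orbit on $G_F/I$ is a unipotent gerbe over the flag variety of $L$. So such sheaves are generated under $L$ by $\mathring I$-equivariant ones. The $P^+$-invariants are thus generated under $L$ by $\mathcal S$. By (F1), they are generated by the $\pind_P(\fl\mod_\theta)$ with $\theta\in\pi(W\cdot\lambda)$. Now average with respect to $(\exp\fm,\chi)$, which commutes with $\pind_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $J_0$ is prounipotent, $\Gamma$ remains fully faithful on $(J_0,\chi)$-invariants. Compose with \eqref{e:dg} and apply Proposition \ref{p:image}.
\end{proof}

\subsection{The abelian equivalence at negative level}
Let $\sT_\lambda\subset\gk\mod^{J_0,\chi}$ be generated by the $\Delta_\theta$ with $\theta\in\pi(W\cdot\lambda)$. The following linkage principle holds at every noncritical level.

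\begin{pro}\label{p:link}
The category of $Z$-locally finite modules in $\sC_0$ is the direct sum, over the orbits $W\cdot\lambda$, of the categories $\sT_\lambda\cap\sC_0$. Each summand is closed under subquotients, and $\Psi_0$ identifies it with $\OO_\lambda$.
\end{pro}

\begin{proof}
We use Kostant's theorem that $Z$-local finiteness is preserved under tensoring with finite-dimensional $\fl$-modules. It shows that the $\Delta_\theta$ and $\bM_\mu$ are $Z$-locally finite. It also shows that $C^*(\fp^+,N)$ is $Z$-locally finite whenever $N$ is.

The complex $C^*(\fp^+,\bM_\mu)$ therefore splits according to central characters. If the summand for $\theta$ is not acyclic, its lowest cohomology contains a highest weight vector, of weight $\mu'$ say. Then $\theta=\pi(\mu')$, and $\mu'$ occurs in $H^*(\on{Lie}\mathring I,\bM_\mu)$. By (F3), $\theta\in\pi(W\cdot\mu)$.

The endofunctor $C^*(\fp^+,\pind_P-)$ of $\fl\mod$ is continuous and $L$-equivariant. By (F1), it carries all of $\fl\mod_{\pi(\mu)}$ to complexes with central characters in $\pi(W\cdot\mu)$. Since
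\[
\RHom(\Delta_{\theta'},\Delta_\theta)=\RHom_\fl\big(E_{\theta'},C^*(\fp^+,\Delta_\theta)\big),
\]
the $\sT_\lambda$ for distinct orbits are mutually orthogonal. Let $\sT$ be their direct sum.

The cohomology modules of objects of $\sT$ are $Z$-locally finite, since the generators are. Conversely, let $N\in\sC_0$ be $Z$-locally finite, and let $N_1$ be the cone of the universal map to $N$ from an object of $\sT$. Then $Z$ acts locally finitely on the cohomology of $\RHom(\bV_0,N_1)$. Its Koszul complex at any $\theta$ is $\RHom(\Delta_\theta,N_1)=0$. Hence $\RHom(\bV_0,N_1)=0$, so $N_1=0$ and $N\in\sT$. This proves the decomposition.

The $Z$-locally finite modules are closed under subquotients, extensions and direct sums, so the same holds for each summand. A nonzero module in $\sT_\lambda\cap\sC_0$ has a singular $Z$-eigenvector. It therefore receives a nonzero map from some $\Delta_\theta$ with $\theta\in\pi(W\cdot\lambda)$. So $\sT_\lambda\cap\sC_0$ is the smallest class containing these $\Delta_\theta$ that is closed under quotients, extensions and direct sums.
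\end{proof}

\begin{re}
Let $M$ be a sum of finite-dimensional generalized $L_0$-eigenspaces, with eigenvalues bounded below in each coset of $\half\bZ$. Then $M\in\sA_0$. The action of $Z$ on singular vectors commutes with $L_0$, because $Z$ preserves the energy grading of $\sW_0$. So every nonzero quotient of $M$ receives a nonzero map from some $M_\theta$. Hence $M\in\OO^{loc}$.
\end{re}

\begin{proof}[Proof of Theorem \ref{t2}]
The forgetful functors from $(J_0,\chi)$-invariants are $t$-exact and conservative. So Proposition \ref{p:km} and \eqref{e:dg} give the $t$-exactness. By Proposition \ref{p:image}, $\Gamma$ then identifies the heart with $\sT_\lambda\cap\sC_0$. Conclude by Proposition \ref{p:link} and Lemma \ref{l:good}.
\end{proof}

\begin{re}\label{r:crit}
At the critical level, Raskin and Yang \cite{RY} give an equivariant $t$-exact equivalence between Hecke eigen-$D$-modules on the affine Grassmannian and $\gk$-modules on which the Feigin--Frenkel centre acts through regular opers. The centre acts on $\Psi_r(N)$ by functoriality, and $\Psi_r$ is faithful. So Theorem \ref{t3} identifies the abelian category of $(J_r,\chi)$-equivariant Hecke eigen-$D$-modules with the modules in $\sA_r$ on which the centre acts through regular opers.
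\end{re}

\section{The Kac--Wakimoto conjecture}\label{s6}

In this section we prove Theorem \ref{t4}. The level is arbitrary and the grading is the Dynkin grading. We write $\fj,J,\delta,\Sing$ for $\fj_0,J_0,\delta_0,\Sing_0$.

We quote from \cite[\S4]{A15} that $H^i_f(N)=0$ for $i\neq0$ whenever $N$ is a graded $G[\![t]\!]$-integrable $\gk$-module. In particular $H^0_f$ is exact on such modules. Let $V=V^k$, and let $V^\vee$ be its contragredient with respect to the Chevalley anti-involution $\sigma$ fixing $\ft$. Then $L_k$ is the image of the canonical map $V\to V^\vee$.

\subsection{Singular vectors as cohomology}

\begin{pro}\label{p:singcoh}
For a graded $G[\![t]\!]$-integrable module $N$, we have $H^0_f(N)\in\sA_0$ and
\[
\Sing H^0_f(N)\simeq H^\delta(\fj,N_\chi).
\]
\end{pro}

\begin{proof}
Let $X\in D^+(\sC_0)$ be the value on $N$ of the derived functor of the largest submodule lying in $\sC_0$. Let $Y$ be the cone of $X\to N$. Injective smooth modules and injective objects of $\sC_0$ are both acyclic for $(\fj,\chi)$-cohomology. Hence $H^*(\fj,Y_\chi)=0$.

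Write $\fj=\fj'\oplus\fj''$, with $\fj'=\fj\cap\fu(\!(t)\!)$ and $\fj''=\fj\cap\fg_{\leqslant0}(\!(t)\!)$. Let $J'$ and $J''$ be the corresponding groups. We have $\fj''\subset t\fg[\![t]\!]$, so the cohomology modules of $Y$ are $J''$-integrable.

\emph{Step 1: $H^*(\fj',Y_\chi)=0$.} Consider evaluation at the base point,
\[
C^*\big(\fj,Y_\chi\otimes\C[J/J']\big)\to C^*(\fj',Y_\chi).
\]
The source is acyclic, since $\C[J/J']$ is a union of finite-dimensional unipotent modules. It remains to see that the map is a quasi-isomorphism. For this we may replace $Y$ by a single $J''$-integrable module. Give the source the Hochschild--Serre filtration for $\fj''$, and filter the target by degree. On the $p$th graded pieces we get the evaluation map
\[
C^*\big(\fj'',\Lambda^p(\fj/\fj'')^*\otimes Y\otimes\C[J'']\big)\to\Lambda^p(\fj')^*\otimes Y .
\]
This is a quasi-isomorphism, because $\Lambda^p(\fj/\fj'')^*\otimes Y$ is $J''$-integrable.

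\emph{Step 2: $C(Y)$ is acyclic.} We extend $C(-)$ to bounded below complexes by direct sum totalization. It commutes with filtered colimits, so by truncation it preserves quasi-isomorphisms.

As a $\fj'$-module, $\sF$ is a union of iterated extensions of the character $-\chi$. So Step 1 gives $H^*(\fj',Y\otimes\sF)=0$. For $m\geqslant1$ put
\[
\fu_m=\bigoplus_{j>0}t^{-2mj}\fg_j[\![t]\!]\supset\fj'.
\]
The subalgebras $\fj'+(\fu_m\cap\fg_{\geqslant i}(\!(t)\!))$ form a finite chain from $\fj'$ to $\fu_m$, each an ideal in the next. By Hochschild--Serre, $H^*(\fu_m,Y\otimes\sF)=0$. The part of $C(Y)$ killed by the $\varphi^*_y$ with $y\notin\fu_m$ is a subcomplex, isomorphic to a shift of $C^*(\fu_m,Y\otimes\sF)$. These subcomplexes exhaust $C(Y)$.

\emph{Step 3.} By Step 2, $C(X)\to C(N)$ is a quasi-isomorphism. Applying Proposition \ref{p:gr} to the truncations of $X$ gives
\[
H^i_f(N)\simeq\Psi_0(H^{i+\delta}X).
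\]
As $\Psi_0$ is faithful, $X$ has cohomology only in degree $\delta$. By Corollary \ref{c:sing},
\[
\Sing H^0_f(N)=\Sing H^\delta X=H^\delta(\fj,X_\chi)=H^\delta(\fj,N_\chi).\qedhere
\]
\end{proof}

\subsection{Duality}
The next lemma is due to Kostant and Lynch \cite{Kos,Lyn}. We recall its proof.

\begin{lem}\label{l:lynch}
If an $\fl$-module $A$ is finitely generated over $U(\fm)$, then $H_i(\fm,A_\chi)=0$ for $i>0$.
\end{lem}

\begin{proof}
For a finitely generated $\fm$-module $B$, let $B^\dagger$ be the space of functionals killed by a power of $\fm$. The functor $B\mapsto B^\dagger$ is exact, by the Artin--Rees property of nilpotent Lie algebras \cite{McC}. It sends $U(\fm)$ to the acyclic module $\C[\exp\fm]$. Hence $H_i(\fm,B)^*=H^i(\fm,B^\dagger)$. For $B=A_\chi$, the space $B^\dagger$ underlies a Whittaker module for $\fl$. Such modules have no higher twisted $\fm$-cohomology \cite{Skr,GG}.
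\end{proof}

\subsubsection{}
Put $\fj^{op}=\fm\oplus\fp^-$. It is a subalgebra of $\gk$ on which $\chi$ is a character. Put
\[
\fq=\fp^+\cap t^{-1}\fg[t^{-1}],\qquad \delta'=\dim\fq=\delta-\dim\fm .
\]

\begin{pro}\label{p:dual}
We have $\dim H^\delta(\fj,V^\vee_\chi)=\dim H_{\delta'}(\fj^{op},V_\chi)$.
\end{pro}

\begin{proof}
Consider the $\ft$-semisimple $\fl$-modules $A$ on which $x$ has finite-dimensional eigenspaces and eigenvalues in $\half\bZ$ bounded below. Decomposing by central character, such an $A$ is a direct sum of finite length modules in the parabolic category $\OO$ for $\fl_{\leqslant0}$. Each of these is finitely generated over $U(\fm)$. By Lemma \ref{l:lynch}, the homology of $A_\chi$ is concentrated in degree $0$. Its dimension, possibly infinite, is additive in $A$, and so depends only on the character of $A$.

The complexes of $\fl$-modules $C^*(\fp^+,V^\vee)$ and $C_*(\fp^-,V)$ are graded by energy, and $\fl$ preserves this grading. The sum of the energy and the eigenvalue of $x$ is the loop rotation degree. In both complexes this degree is bounded below with finite-dimensional pieces, since $\fp^+$ contains only finitely many letters $at^n$ with $n\leqslant0$. So each energy component is a complex of modules of the above kind.

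Since $\sigma$ exchanges the letters with $d>0$ and $d<0$, the two complexes are graded duals. Thus $H^q(\fp^+,V^\vee)$ and $H_q(\fp^-,V)$ have the same character in each energy. By Poincar\'e duality for $\fm$, the two Hochschild--Serre spectral sequences collapse, and give
\begin{align*}
H^\delta(\fj,V^\vee_\chi)&\simeq H_0\big(\fm,H^{\delta'}(\fp^+,V^\vee)_\chi\big),\\
H_{\delta'}(\fj^{op},V_\chi)&\simeq H_0\big(\fm,H_{\delta'}(\fp^-,V)_\chi\big).
\end{align*}
The right-hand sides have the same dimension.
\end{proof}

\subsection{A Koszul computation}

\begin{pro}\label{p:koszul}
We have $\dim H_{\delta'}(\fj^{op},V_\chi)\leqslant1$.
\end{pro}

\begin{proof}
Put $\fa=\fj^{op}\cap t^{-1}\fg[t^{-1}]$ and $\fs=\fj^{op}\cap\fg[t]$. Then
\[
\fj^{op}=\fa\oplus\fs,\qquad t^{-1}\fg[t^{-1}]=\fa\oplus\fq,
\]
and $\fs$ is finite-dimensional. The module $V_\chi$ is free over $U(\fa)$ on the ordered words in $\fq$. So the Hochschild--Serre spectral sequence for the subalgebra $\fa$ has a single row. The homology is therefore computed by the quotient complex
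\[
K_i=\big(V_\chi\otimes\Lambda^i(\fj^{op}/\fa)\big)_\fa\simeq\Sym\fq\otimes\Lambda^i\fs .
\]
This complex is graded by energy. Its graded pieces are finite-dimensional, since $d>0$ on $\fq$.

Fix any $r$, and filter $K$ by the weight $\nu_r$ of its monomial basis. We compute the leading term of the differential. The terms involving a bracket in $\fs$ lower the weight by $r/2$. For letters $s\in\fs$ and $q_i\in\fq$, \eqref{e:comm} gives
\[
s\,q_1\cdots q_m\vac=\sum_i\omega(s,q_i)\,q_1\cdots\widehat{q_i}\cdots q_m\vac+(\text{words of lower weight})\vac .
\]
Straighten the remaining words, with $\fa$ on the left and $\fg[t]$ on the right. For $y\in\fa$, the relation $\bar yv\otimes\xi=-v\otimes\on{ad}(y)\xi$ in $K$ removes $y$ without raising the weight. So these words contribute only basis vectors of lower weight.

Thus $\gr K$ is the Koszul chain complex of $\fs$ acting on $\Sym\fq$ by constant vector fields, through the map $\fs\to\fq^*$ given by $\omega$. This map is surjective. Indeed, a subspace $\fg_jt^n$ of $\fq$ has $j>1$ and $-j<n\leqslant-1$. It pairs perfectly with $\fg'_{1-j}t^{-1-n}$, which lies in $\fs$.

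The homology of $\fq^*$ acting on $\Sym\fq$ is a line in degree $\delta'$. Hence
\[
H_i(\gr K)\simeq\Lambda^{i-\delta'}\ker(\fs\to\fq^*),
\]
which is a line for $i=\delta'$. The filtration is finite in each energy, so the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
By exactness we have maps
\[
\sW\twoheadrightarrow H^0_f(L_k)\hookrightarrow H^0_f(V^\vee).
\]
Suppose $H^0_f(L_k)\neq0$. Then the image $v$ of the vacuum is a nonzero singular vector that generates it. By Propositions \ref{p:singcoh}, \ref{p:dual} and \ref{p:koszul}, $v$ spans $\Sing H^0_f(V^\vee)$. Any nonzero submodule of $H^0_f(L_k)$ lies in $\sA_0$, so it contains a nonzero singular vector, and therefore contains $v$. Thus $H^0_f(L_k)$ is a simple $\sW$-module. It is therefore the simple graded quotient of $\sW$.
\end{proof}

\end{document}
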